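\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cJ{\mathcal J}\def\cK{\mathcal K}
\def\ka{\kappa}\def\vk{\varkappa}\def\la{\lambda}\def\ve{\varepsilon}\def\si{\sigma}\def\pa{\partial}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Periodic matrix KdV and NLS equations]{Weyl--Titchmarsh functions and sharp well-posedness of the periodic matrix KdV and NLS equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic KdV and cubic NLS equations with matrix-valued unknowns are studied by means of the Weyl--Titchmarsh functions of their Lax operators. Modulo conjugation by constant unitary matrices, the matrix KdV equation is globally well-posed in $H^{-1}$. Without passing to the quotient it is well-posed in $H^{-1/2}$ and, unlike the scalar equation, in no larger Sobolev space. The cubic NLS equation (scalar or matrix, focusing or defocusing) is globally well-posed modulo constant unitary factors in $H^s$ for all $s\in(-\frac12,0)$. The Wick-ordered scalar NLS equation is globally well-posed in $H^s$ for all $s\in(-\frac14,0)$.
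\end{abstract}

\maketitle

\section{Introduction}

Let us first recall what is known about the {\it scalar} equations on the circle $\T=\R/\Z$. We restrict ourselves to the question of how rough the initial data may be.

The Korteweg--de Vries equation preserves the periodic spectrum of the Sturm--Liouville operator, and the Dirichlet spectral data provide canonical variables for it \cite{FM}. Bourgain \cite{Bo} proved well-posedness in $L^2$, and Fourier methods later reached $H^{-1/2}$ \cite{KPV}, \cite{CKSTT}. Using the inverse spectral theory, Kappeler and Topalov \cite{KT} extended the flow continuously to $H^{-1}$. Molinet \cite{Mo12} showed that no further extension exists. Killip and Vi\c san \cite{KV} found another proof, the method of commuting flows, which also works on the line.

For the cubic nonlinear Schr\"odinger equation the picture is less complete. It is well-posed in $L^2(\T)$ \cite{Bo} and ill-posed in $H^s(\T)$, $s<0$, because the phase of the solution rotates with a speed proportional to the mass \cite{Mo09}, \cite{GO}. Removing this rotation gives the {\it Wick-ordered} equation. The latter is well-posed in the Fourier--Lebesgue spaces \cite{GH}, \cite{OW}, but these contain no Sobolev space of negative order. In $H^s(\T)$, Guo and Oh \cite{GO} constructed solutions for $s>-\frac18$, without uniqueness or continuous dependence. A priori bounds hold for $s>-\frac12$ \cite{KVZ}, while norm inflation occurs for $s\le-\frac12$ \cite{Oh}. On the line, well-posedness for $s>-\frac12$ was proved in \cite{HKV}. That proof relies on local smoothing, which is absent on the circle. To our knowledge, well-posedness of the periodic Wick-ordered equation has been open in every $H^s$ with $s<0$.

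In the {\it vector-valued} case, Chelkak and Korotyaev \cite{CK} characterized the Weyl--Titchmarsh functions of matrix Sturm--Liouville operators on the unit interval; see also \cite{MT}, \cite{Bon}. They named the matrix KdV equation \cite{CD}, \cite{Ol} as a possible application. The approach of \cite{KT} is not available here: the spectral curve is no longer hyperelliptic and may have non-real branch points \cite{BBK}.

\smallskip

In this paper we consider the equations
\begin{align}
\label{KdV} V_t&=X(V):=-V'''+3(V^2)',\\
\label{NLS} iq_t&=-q''+2\ve\,qq^*q,\qquad \ve=\pm1,
\end{align}
on $\T$, where $V=V^*$ is an $N\times N$ matrix and $q$ is an $N_1\times N_2$ matrix. Equation \eqref{NLS} includes the scalar NLS equation and the Manakov system. Both equations have unique global smooth solutions for smooth data, by the usual energy method. The needed a priori bounds follow from the conservation of the integrals of
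\[
\tr V^2,\quad \tr(\tfrac12V'^2+V^3),\quad \tr(\tfrac12V''^2+5VV'^2+\tfrac52V^4)
\]
for \eqref{KdV}, and of the mass and the energy for \eqref{NLS}. We denote either flow by $\Phi_t$. It commutes with the action of a compact group $\cG$ of {\it constant} matrices:
\[
V\mapsto UVU^*,\ \ \cG=U(N),\qquad\text{or}\qquad q\mapsto U_1qU_2^*,\ \ \cG=U(N_1)\times U(N_2).
\]
For the scalar NLS equation this is multiplication by a constant phase. The orbit space $H^s/\cG$ is a complete metric space with the distance
\[
\dist(V,W)=\min_{U\in\cG}\|U\cdot V-W\|_{H^s}.
\]
As in \cite{KT}, \cite{KV}, we call an equation {\it well-posed} in a space $\mathcal X$ if its flow on smooth data extends to a continuous map $\R\times\mathcal X\to\mathcal X$. The extension is then unique and is again a flow. Our main results are the following.

\begin{theorem}[\bf Matrix KdV modulo unitary matrices]\label{T1}
For all $N\ge1$ and $-1\le s<0$, equation \eqref{KdV} is well-posed in $H^s/\cG$.
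\end{theorem}

The quotient is needed exactly below $H^{-1/2}$. Let $E_{jk}$ denote the matrix units.

\begin{theorem}[\bf The threshold $H^{-1/2}$]\label{T2}
(i) For $-\frac12\le s<0$, equation \eqref{KdV} is well-posed in $H^s$.

\noindent (ii) Let $N\ge2$ and $s<-\frac12$. Put $J=\frac{3i}{2\pi}(E_{11}-E_{22})$,
\[
V=(E_{12}+E_{21})\cos2\pi x,\qquad V_k=V+\sqrt k\,(e^{2\pi ikx}E_{12}+e^{-2\pi ikx}E_{21}).
\]
Then $V_k\to V$ in $H^s$, but $\Phi_tV_k\to e^{tJ}(\Phi_tV)e^{-tJ}$ in $H^s$, locally uniformly in $t$. Since $[J,V]\ne0$, equation \eqref{KdV} is not well-posed in $H^s$.
\end{theorem}

\begin{theorem}[\bf NLS modulo unitary matrices]\label{T3}
For all $N_1,N_2\ge1$, both signs $\ve$ and all $-\frac12<s<0$, equation \eqref{NLS} is well-posed in $H^s/\cG$.
\end{theorem}

\begin{theorem}[\bf Wick-ordered NLS]\label{T4}
For both signs $\ve$ and all $-\frac14<s<0$, the scalar equation
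\begin{equation}\label{Wick}
iu_t=-u''+2\ve\Big(|u|^2-2\int_0^1|u|^2dx\Big)u
\end{equation}
is well-posed in $H^s$.
\end{theorem}

\begin{remark}
The lower bounds on $s$ in Theorems \ref{T1} and \ref{T3} are sharp, by \cite{Mo12} and \cite{Oh} applied to scalar solutions. For $N=1$, Theorem \ref{T1} is the theorem of \cite{KT}. If the mean of $V$ is a scalar matrix, then a local version of Theorem \ref{T2}(i) also follows from the bilinear estimates of \cite{KPV}, which do not use commutativity. Theorems \ref{T3} and \ref{T4} appear to be new already for the scalar equation.
\end{remark}

The general strategy of the proofs is described in Sect.~\ref{SStrategy}. We follow \cite{KV} in approximating $\Phi$ by flows $\Phi^\ka$ that commute with it. The choice of these flows and the compactness arguments are matrix versions of those in \cite{KVZ}, \cite{KV}, \cite{HKV}. In \cite{KV} and \cite{HKV}, the flows are compared through an unknown that determines the potential itself. Such a comparison must fail in our range of regularity.

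Instead, we use the Gram matrix $\psi^*\psi$ of a solution of the Lax pair. It does not feel constant unitary factors, and its time derivative makes sense for the rough potentials in question. A short uniqueness argument shows that it determines the potential up to $\cG$ (for NLS, together with a second, indefinite, Gram matrix). Variables of this kind are classical in the gauge equivalence between the NLS equation and the Heisenberg chain \cite{ZT}; see \cite{JS} for rough periodic solutions of the latter. The KdV equation is treated in Sect.~\ref{SKdV} and the NLS equation in Sect.~\ref{SNLS}. The phase in Theorem \ref{T4} is recovered from an exact identity relating the Weyl--Titchmarsh functions at two different energies.

\smallskip

We end the introduction with two remarks on what is not done here.

\begin{remark}
The group $U(N)$ fixes the Dirichlet eigenvalues and conjugates the residues in the spectral data of \cite{CK}. Thus Theorem \ref{T1} defines the KdV evolution of these eigenvalues for all potentials in $H^{-1}$. We do not construct canonical variables, and we do not treat the equations on the line.
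\end{remark}

\begin{remark}
We do not know whether \eqref{Wick} is well-posed for $-\frac12<s\le-\frac14$. By Theorem \ref{T3}, only a constant phase remains to be controlled there, and the restriction $s>-\frac14$ enters only through \eqref{ER}. A formal computation with one fast soliton suggests that, in the focusing case, Wick ordering is insufficient below $s=-\frac13$. We have not proved this.
\end{remark}

\section{Preliminaries}

\subsection{Elementary estimates.}
Below $\int$ without limits is the integral over $x\in[0,1]$, $|A|$ is the Hilbert--Schmidt norm, $\|\cdot\|_p$ is the norm in $L^p$, and $\{A,B\}=AB+BA$. Constants may depend on $s$ and on the sizes of the matrices. For real $\ka$, $|\ka|\ge1$, put
\[
\|f\|_{\gamma,\ka}^2=\sum_{\xi\in2\pi\Z}(4\ka^2+\xi^2)^\gamma|\hat f(\xi)|^2 .
\]
Then $\|(\pa\pm2\ka)^{-1}f\|_{\gamma+1,\ka}=\|f\|_{\gamma,\ka}$. For $\ka\ge1$ one has
\begin{gather}
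\label{e1} \|f\|_\infty\le\sum|\hat f(\xi)|\le C\ka^{\frac12-\gamma}\|f\|_{\gamma,\ka}\qquad(\gamma>\tfrac12),\\
\label{e2} \|f\|_{-1,\ka}\le C\ka^{-\frac12}\|f\|_1,\qquad \|(\pa\pm2\ka)^{-1}f\|_\infty\le C\|f\|_1,\\
\label{e3} \|f\|_{s,\ka}^2\asymp\int_\ka^\infty k^{2s+1}\|f\|_{-1,k}^2\,dk\qquad(-1<s<0).
\end{gather}
If $\nu=s+\frac12>0$, then
\begin{equation}\label{e4}
\|fh\|_{\gamma,\ka}\le C\ka^{-\nu}\|f\|_{s+1,\ka}\|h\|_{\gamma,\ka},\qquad|\gamma|\le s+1.
\end{equation}
Indeed, the case $\gamma=s+1$ follows from \eqref{e1} and Young's inequality, and the other cases follow by duality and interpolation. Finally, a set is precompact in $H^s$, $s<0$, iff $\|f\|_{s,\ka}\to0$ uniformly on it as $\ka\to\infty$.

\subsection{General strategy.}\label{SStrategy}
We use the letter $V$ for the unknown of either equation, and we also allow the trivial group $\cG$. Let $\cK$ be any set of smooth functions that is precompact in $H^s$.

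\smallskip\noindent{\bf Step 1.} We construct a set $\cK^*\supset\cK$ of smooth functions and flows $\Phi^\ka$, $\ka\ge\ka_0$, such that:

\noindent (A) $\cK^*$ is precompact in $H^s$ and invariant under $\Phi$ and $\Phi^\ka$, and these flows commute on it;

\noindent (B) for fixed $\ka$ and $T$, the map $(t,V)\mapsto\Phi^\ka_tV$ is uniformly continuous on $[-T,T]\times\cK^*$ in the norm of $H^s$.

\smallskip\noindent{\bf Step 2.} By (A), the curve $t\mapsto\Phi_t\Phi^\ka_{-t}V$ is generated by the difference of the two vector fields. We use its Lax pair to prove:

\noindent (C) if $V_n\in\cK^*$, $\ka_n\to\infty$, the times $t_n$ are bounded, and
\[
V_n\to V,\qquad\Phi_{t_n}\Phi^{\ka_n}_{-t_n}V_n\to\widetilde V\quad\text{in }H^s,
\]
then $\widetilde V\in\cG\cdot V$.

\begin{lemma}\label{LStrategy}
If (A)--(C) hold for every $\cK$, then the equation is well-posed in $H^s/\cG$.
\end{lemma}

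\begin{proof}
By (C) and precompactness, $\dist(\Phi_t\Phi^\ka_{-t}W,W)\to0$ as $\ka\to\infty$, uniformly for $|t|\le T$ and $W\in\cK^*$. Take $W=\Phi^\ka_tV$. Then $\dist(\Phi_tV,\Phi^\ka_tV)\to0$ uniformly on $[-T,T]\times\cK$. By (B), $\Phi$ is uniformly continuous on this set as a map into $H^s/\cG$. Hence it maps Cauchy sequences $(t_n,V_n)$ with smooth $V_n$ to Cauchy sequences, and so it extends continuously to $\R\times H^s$. The extension is constant on the orbits of $\cG$, because $\Phi$ commutes with $\cG$.
\end{proof}

\section{The matrix KdV equation}\label{SKdV}

\subsection{Weyl--Titchmarsh functions.}
For $\ka\ge1$ let
\[
\cB_\ka=\{V=V^*\in H^{-1}:\ \|V\|_{-1,\ka}<\delta\ka^{1/2}\},
\]
where $\delta>0$ is a small constant. These balls increase with $\ka$. The Weyl--Titchmarsh functions of $-\pa^2+V$ on the half-lines from $x$ to $\pm\infty$, at the energy $-\ka^2$, are periodic solutions of the Riccati equation
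\begin{equation}\label{Ric}
M_\pm'+M_\pm^2=V+\ka^2,\qquad M_\pm=\mp\ka+\mu_\pm .
\end{equation}
We take this equation as their definition.

\begin{lemma}\label{LW}
If $\delta$ is small enough, then the following hold for $V\in\cB_\ka$.

\noindent (i) Equation \eqref{Ric} has unique periodic solutions with $\|\mu_\pm\|_2\le2\delta\ka^{1/2}$. They are Hermitian, they are analytic and Lipschitz functions of $V$ with values in $L^2$, and
\begin{equation}\label{mu}
\tfrac12\|V\|_{-1,\ka}\le\|\mu_\pm\|_2\le2\|V\|_{-1,\ka}.
\end{equation}
The equation $y'+\{M_+,y\}=0$ has no nonzero periodic solution.

\noindent (ii) Put $d=\mu_--\mu_+$ and $b=\frac12(\mu_++\mu_-)$. Then
\begin{equation}\label{dinf}
\|d\|_\infty\le C\ka^{1/2}\|V\|_{-1,\ka},
\end{equation}
so $g=(M_--M_+)^{-1}=(2\ka+d)^{-1}$ is well defined. Moreover,
\begin{gather}
\label{db} \ka d=V-b'-\tfrac12(\mu_+^2+\mu_-^2),\qquad 4\ka b=-d'-\{b,d\},\\
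\label{g} g'=M_+g+gM_-=M_-g+gM_+ .
\end{gather}
The map $V\mapsto g'$ is Lipschitz from $\cB_\ka$ to $L^2$. For $j=0,1,\dots$, it maps $H^j$-bounded subsets of $\cB_\ka$ to bounded subsets of $H^{j+1}$.
\end{lemma}

\begin{proof}
(i) Write \eqref{Ric} as $\mu_\pm=(\pa\mp2\ka)^{-1}(V-\mu_\pm^2)$. By \eqref{e2},
\[
\|(\pa\mp2\ka)^{-1}(fh)\|_2\le C\ka^{-1/2}\|f\|_2\|h\|_2 .
\]
So the right-hand side is a contraction in the stated ball, and all claims follow.

(ii) Subtracting the two fixed point equations gives
\begin{equation}\label{dform}
d=4\ka(4\ka^2-\pa^2)^{-1}V-(\pa+2\ka)^{-1}\mu_-^2+(\pa-2\ka)^{-1}\mu_+^2 .
\end{equation}
Together with \eqref{e1} and \eqref{e2}, this yields \eqref{dinf} and shows that $d$ and $g$ are Lipschitz with values in $L^\infty$. The identities \eqref{db} are the sum and the difference of equations \eqref{Ric}. Next,
\[
(g^{-1})'=M_+^2-M_-^2=-M_-g^{-1}-g^{-1}M_+,
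\]
which gives the first formula in \eqref{g}; the second one is its adjoint. The last claims follow from \eqref{g} and from bootstrapping in \eqref{Ric}.
\end{proof}

Integrating the trace of \eqref{Ric}, we get
\begin{equation}\label{alpha}
\alpha_\ka(V):=\|\mu_+\|_2^2=\int\tr V+2\ka\int\tr\mu_+ .
\end{equation}
Now vary \eqref{Ric}, multiply by $g$ and use $g'=\{M_+,g\}+I$. This shows that the gradient of $\int\tr\mu_+$ is $-g$. Hence
\begin{equation}\label{Xk}
V_t=X_\ka(V):=4\ka^2V'+16\ka^5g'
\end{equation}
is the Hamiltonian equation $V_t=\pa\nabla H_\ka$ with
\[
H_\ka=2\ka^2\int\tr V^2-16\ka^5\int\tr\mu_+ .
\]
Equation \eqref{KdV} has the same form, with $H=\int\tr(\frac12V'^2+V^3)$. We denote the flow of \eqref{Xk} by $\Phi^\ka$.

\subsection{Lax pairs and conservation laws.}
Fix a second parameter $\vk\ne\ka$ and put
\[
\la=-\vk^2,\qquad\theta=\frac{\ka^2}{\ka^2+\la}.
\]
From now on $M$ denotes the function $M_+$ for the parameter $\vk$, while $M_\pm,\mu_\pm,d,b,g$ refer to $\ka$. For a solution of $\psi'=M\psi$, which also solves $-\psi''+V\psi=\la\psi$, define $\chi=\psi'-b\psi$ and
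\begin{align*}
P\psi&=(2V+4\la)\psi'-V'\psi,\\
P_\ka\psi&=4\ka^2\psi'-8\ka^3\theta\,g\chi,\\
\cF&=4\psi'^*\psi'-2\psi^*V\psi+8\la\,\psi^*\psi,\\
\cF_\ka&=4\theta^2\chi^*(2\ka g)\chi-2\theta^2\psi^*(\ka d)\psi+4\la\theta(1+\theta)\,\psi^*\psi .
\end{align*}

\begin{lemma}\label{LLax}
Let $V(t)\in\cB_\ka\cap\cB_\vk$ be a smooth solution of $V_t=c_1X(V)+c_2X_\ka(V)$ with real constants $c_1,c_2$. Then $\alpha_\vk(V(t))$ is constant, and there is an invertible matrix function $\psi(x,t)$ such that
\[
\psi'=M\psi,\qquad\psi_t=(c_1P+c_2P_\ka)\psi,\qquad\psi(0,0)=I .
\]
It satisfies $(\psi^*\psi)_t=(c_1\cF+c_2\cF_\ka)'$.
\end{lemma}

\begin{proof}
First fix $t$ and let $\psi'=M\psi$. Direct differentiation gives
\begin{equation}\label{LaxP}
(P\psi)''-(V-\la)P\psi=X(V)\psi,\qquad\psi^*P\psi+(P\psi)^*\psi=\cF' .
\end{equation}
We claim that the same holds for $P_\ka$, $X_\ka$ and $\cF_\ka$. Put $\Lambda=\ka^2+\la$ and
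\[
\chi_\pm=\psi'-M_\pm\psi=\chi\pm\tfrac12g^{-1}\psi .
\]
By \eqref{Ric}, $\chi_\pm'=-M_\pm\chi_\pm-\Lambda\psi$. By \eqref{g}, the function $\phi=g\chi_+=g\chi+\frac12\psi$ satisfies $\phi'=M_-\phi-\Lambda g\psi$. One more differentiation gives
\[
\phi''-(V-\la)\phi=-2\Lambda g'\psi .
\]
Since $\psi'''-(V-\la)\psi'=V'\psi$, the first identity in \eqref{LaxP} follows for $P_\ka$ and $X_\ka$. Using \eqref{g} again, and $\psi^*\chi=\chi^*\psi$, we find
\[
(\chi_+^*g\chi_-)'=-\Lambda(\psi^*g\chi+\chi^*g\psi),\qquad
\chi_+^*g\chi_-=\chi^*g\chi-\tfrac14\psi^*(2\ka+d)\psi .
\]
This gives the second identity for $P_\ka$ and $\cF_\ka$.

Write $(c_1P+c_2P_\ka)\psi=p\psi$, where $p$ is periodic in $x$, and put $y=p'+[p,M]$. Then $(p\psi)'-Mp\psi=y\psi$. Differentiating this and using the first identities, we obtain
\begin{equation}\label{yeq}
y'+\{M,y\}=c_1X(V)+c_2X_\ka(V).
\end{equation}
The function $M_t$ solves the same equation, so $M_t=p'+[p,M]$ by Lemma \ref{LW}(i). This is the compatibility condition for the system $\psi'=M\psi$, $\psi_t=p\psi$. It also shows that $\int\tr M$ is constant. Since $\int V$ is constant, so is $\alpha_\vk$, by \eqref{alpha}.
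\end{proof}

\subsection{Proof of Theorem \ref{T1}.}\label{SProof1}
{\bf Step 1.} Choose $\ka_0$ such that $\|W\|_{-1,\ka_0}\le\frac18\delta\ka_0^{1/2}$ for all $W\in\cK$. Let $\cK^*$ consist of all smooth $V\in\cB_{\ka_0}$ for which some $W\in\cK$ satisfies $\alpha_\vk(V)=\alpha_\vk(W)$ for all $\vk\ge\ka_0$. By \eqref{mu},
\begin{equation}\label{apriori}
\|V\|_{-1,\vk}\le4\|W\|_{-1,\vk},\qquad\vk\ge\ka_0 .
\end{equation}
Hence $\cK^*\subset\frac12\overline{\cB}_{\ka_0}$. Also, $\cK^*$ is precompact in $H^s$; for $s>-1$ we use \eqref{e3} here.

Up to a translation in $x$, \eqref{Xk} is an ordinary differential equation with a Lipschitz right-hand side. By Lemma \ref{LW}(ii) and induction on $j$, its solutions with smooth data remain smooth as long as they stay in $\cB_{\ka_0}$. By Lemma \ref{LLax}, both flows preserve all $\alpha_\vk$ in this ball (the case $\vk=\ka$ follows by continuity). Thus trajectories starting in $\cK^*$ never leave it. Property (B) follows from Gronwall's inequality and precompactness.

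The flow $\Phi$ preserves $H_\ka$. So the Poisson bracket of $H$ and $H_\ka$ vanishes, and the vector fields $X$ and $X_\ka$ commute. Therefore $\Phi^\ka$ maps smooth solutions of \eqref{KdV} in $\cK^*$ to smooth solutions. By uniqueness, the flows commute. This proves (A).

\smallskip\noindent{\bf Step 2.} Fix $\vk=\ka_0$. Let $Y$ solve $Y'=MY$, $Y(0)=I$. On the closure of $\cK^*$, the matrices $Y^{\pm1}$ are bounded in $H^1(0,1)$ and depend continuously on $V$. By \eqref{mu}--\eqref{db}, as $\ka\to\infty$,
\[
\theta\to1,\qquad\|b\|_2\to0,\qquad\|2\ka g-I\|_\infty\to0,\qquad\|\ka d-V\|_{H^{-1}}\to0
\]
uniformly on $\cK^*$. Compare the formulas for $\cF$ and $\cF_\ka$, recalling that $H^1$ is an algebra. For each $f\in C_c^\infty(0,1)$ we get
\[
\Big|\int f'(\cF-\cF_\ka)\Big|\le o(1)\,\|\psi\|_{H^1(0,1)}^2,
\]
where $o(1)$ depends only on $f$, $\cK^*$ and $\ka$.

Apply Lemma \ref{LLax} to the curves $\Phi_t\Phi_{-t}^{\ka_n}V_n$ from (C), with $c_1=1$ and $c_2=-1$. Since $\psi_n(x,t)=Y_n(x,t)\psi_n(0,t)$, we obtain
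\begin{equation}\label{key}
\Big|\frac d{dt}\int f\psi_n^*\psi_n\Big|\le o(1)\,|\psi_n(0,t)|^2,\qquad n\to\infty .
\end{equation}
For a fixed nonzero $f\ge0$ we have $\tr\int f\psi_n^*\psi_n\asymp|\psi_n(0,t)|^2$. So $\psi_n(0,t)$ is bounded on bounded time intervals, by Gronwall's inequality. Along a subsequence, $\psi_n(\cdot,0)\to\psi$ and $\psi_n(\cdot,t_n)\to\widetilde\psi$ in $H^1(0,1)$. Here $\psi$ is invertible, and
\[
\psi'=M\psi,\qquad\widetilde\psi'=\widetilde M\widetilde\psi,
\]
where $M$ and $\widetilde M$ correspond to $V$ and $\widetilde V$. By \eqref{key}, $\widetilde\psi^*\widetilde\psi=\psi^*\psi$ on $[0,1]$.

Thus $U(x)=\widetilde\psi\psi^{-1}$ is unitary, and
\[
U'U^*=\widetilde M-UMU^* .
\]
The left-hand side is anti-Hermitian and the right-hand side is Hermitian, so both vanish. Hence $U$ is constant and $\widetilde M=UMU^*$. By \eqref{Ric}, $\widetilde V=UVU^*$. This proves (C), and Lemma \ref{LStrategy} applies. \qed

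\subsection{Proof of Theorem \ref{T2}(i).}
Now $\cK^*$ is precompact in $H^{-1/2}$. By Lemma \ref{LStrategy} with the trivial group, it suffices to show that $U=I$ in the preceding proof.

The identity $8\ka^3g=4\ka^2-2\ka d+2\ka gd^2$ and the second formula in \eqref{db} give
\begin{equation}\label{Pk}
P_\ka\psi=\theta\big[(2\ka d+4\la)\psi'-\ka d'\psi-\ka(bd+3db)\psi-2\ka gd^2\chi\big].
\end{equation}
Since $\ka\|V\|_{-1,\ka}^2\le\|V\|_{-1/2,\ka}^2\to0$, formulas \eqref{mu}, \eqref{dinf} and \eqref{dform} show that
\[
\ka\|\mu_\pm\|_2^2\to0,\qquad\|d\|_\infty\to0,\qquad\|\ka d-V\|_{H^{-1/2}}\to0
\]
uniformly on $\cK^*$. So the last two terms in \eqref{Pk} are $o(1)|\psi(0,t)|$ in $L^1(0,1)$.

The function $M$ is bounded in $H^{1/2}$. Indeed, its fixed point equation first bounds it in $H^{1/2}+L^\infty\subset L^4$, and then in $H^{1/2}$. Since $H^1$ multiplies $H^{1/2}$, for $f\in C_c^\infty(0,1)$ we have
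\begin{equation}\label{half}
\|f\psi'\|_{H^{1/2}}+\|(f\psi)'\|_{H^{1/2}}\le C_f|\psi(0,t)| .
\end{equation}
Integrating by parts in the term with $\ka d'-V'$, we conclude that
\[
\Big|\frac d{dt}\int f\psi_n\Big|=\Big|\int f(P-P_{\ka_n})\psi_n\Big|\le o(1)\,|\psi_n(0,t)| .
\]
Hence $\widetilde\psi=\psi$, that is, $U=I$. \qed

\subsection{Proof of Theorem \ref{T2}(ii).}
For a potential $W$ of mean zero, put
\[
\cJ(W)=\int[W,\pa^{-1}W].
\]
This matrix is conserved by \eqref{KdV}, because its time derivative equals $2\int[W,-W''+3W^2]=0$. In our example,
\[
\cJ(V)=0,\qquad\cJ(V_k)=\frac i\pi(E_{11}-E_{22})=\frac23J\quad(k\ge2).
\]

The set $\cK=\{V_k\}$ is precompact in $H^{-1}$. By \eqref{apriori} and \eqref{e3}, the solutions $W_k(t)=\Phi_tV_k$ are bounded in $H^{-1/2}$. Let $M_k$ and $\psi_k$ be given by Lemma \ref{LLax} with $c_1=1$, $c_2=0$, $\vk=\ka_0$. As above, $M_k$ is bounded in $H^{1/2}$.

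Let $|t|\le T$. Apply Gronwall's inequality to $\int f|\psi_kv|^2$, where $v$ is a constant vector, using $(\psi^*\psi)_t=\cF'$. It shows that $\psi_k(0,t)^{\pm1}$ is bounded. Hence the functions $\psi_k(\cdot,t)$ lie in a compact subset of $H^1_{loc}(\R)$. We have
\begin{equation}\label{Ppsi}
P\psi=3W\psi'-(W\psi)'+4\la\psi'
\end{equation}
for the potential $W$. So, by \eqref{half}, the functions $\psi_k$ are uniformly Lipschitz in $t$ as distributions. Pass to a subsequence such that $\psi_k\to\psi$ in $C_tH^1_{loc}$. Then $M_k\to M$ in $C_tL^2$ and, by interpolation, in $C_tL^p$ for all $p<\infty$. Also $W_k\to W$ in $C_tH^s$. By Theorem \ref{T1}, $W(t)$ is unitarily conjugate to $\Phi_tV$. In particular, $W$, $M$ and $\psi$ are smooth in $x$, uniformly in $t$, and $\cJ(W(t))=0$.

We now pass to the limit in \eqref{Ppsi}. By \eqref{Ric},
\[
W_k\psi_k'=\Big(\tfrac12[M_k',M_k]+\tfrac12(M_k^2)'+M_k^3+\la M_k\Big)\psi_k .
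\]
Every term converges to the corresponding term for $W$, except possibly the commutator. The commutator is bounded in $L^\infty_tH^{-1}$. Along a further subsequence it converges weak-$*$ to $[M',M]+j$, where $j$ is periodic and anti-Hermitian. Thus
\[
\psi_t=(p+\tfrac32j)\psi,\qquad p=(2W+4\la)M-W' .
\]
The functions $\psi^{\pm1}$ and $M$ are then Lipschitz in $t$ with values in $H^{-2}_{loc}$. Cross-differentiation with $\psi'=M\psi$ gives
\[
M_t=p'+[p,M]+\tfrac32[j,M]+\tfrac32j' .
\]
The matrix $p'+[p,M]$ is the unique periodic solution of \eqref{yeq} with the Hermitian right-hand side $X(W)$, so it is Hermitian. The matrices $M_t$ and $[j,M]$ are Hermitian too. Hence $j'=0$.

To find $j$, write $M_k=\pa^{-1}W_k+e_k$. Then $e_k'=\vk^2-M_k^2$, so $e_k$ converges in $C_tH^1$. Therefore the difference
\[
\int[M_k',M_k]-\cJ(W_k)=2\int[W_k,e_k]+\int[e_k',e_k]
\]
converges to the same expression for $W$. It follows that
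\[
j=\int j=\lim\cJ(W_k)-\cJ(W)=\tfrac23J .
\]
Consequently $W_t=M_t'+\{M,M_t\}=X(W)+[J,W]$. So $e^{-tJ}We^{tJ}$ is the smooth solution of \eqref{KdV} with initial value $V$. The limit does not depend on the subsequence, and the proof is complete. \qed

\section{The NLS equation}\label{SNLS}

\subsection{Weyl--Titchmarsh functions.}
Let $-\frac12<s<0$ and $\nu=s+\frac12$. Put $r=\ve q^*$ and
\[
Q=\begin{pmatrix}0&q\\ r&0\end{pmatrix},\quad
\si=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\quad
\eta=\begin{pmatrix}I&0\\0&-\ve I\end{pmatrix},\quad A(\ka)=\ka\si+Q .
\]
Then $\eta Q^*\eta=-Q$, and \eqref{NLS} reads $Q_t=i\si(Q''-2Q^3)$. For real $\ka$, $|\ka|\ge1$, we now set
\[
\cB_\ka=\{q\in H^s:\ \|Q\|_{s,\ka}<\delta|\ka|^\nu\} .
\]
The two Weyl--Titchmarsh functions of the system $\psi'=A(\ka)\psi$ are the blocks of the periodic solution of
\begin{equation}\label{RicD}
\Gamma'-2\ka\si\Gamma=Q-\Gamma Q\Gamma,\qquad\Gamma=\Gamma_\ka=\begin{pmatrix}0&\widetilde m_\ka\\ m_\ka&0\end{pmatrix}.
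\end{equation}
In particular, $m'=r-2\ka m-mqm$. If $\delta$ is small, then by \eqref{e4} and the contraction principle, \eqref{RicD} has a unique solution with
\begin{equation}\label{Gam}
\|\Gamma\|_{s+1,\ka}\le2\|Q\|_{s,\ka},\qquad\text{and then}\qquad\|\Gamma\|_\infty\le C|\ka|^{-\nu}\|Q\|_{s,\ka}\le\tfrac12 .
\end{equation}
It is analytic and Lipschitz in $q\in\cB_\ka$. By bootstrapping, it is one derivative smoother than $q$. Uniqueness gives $\eta\Gamma_\ka^*\eta=-\Gamma_{-\ka}$. Define
\[
F=I+\Gamma,\qquad\Delta=\ka\si+Q\Gamma,\qquad G_\ka=F\si F^{-1}=\si(I-\Gamma)(I+\Gamma)^{-1}.
\]
The matrix $\Delta$ is block diagonal, and
\begin{equation}\label{FG}
F'=A(\ka)F-F\Delta,\qquad G_\ka'=[A(\ka),G_\ka],\qquad\eta G_\ka^*\eta=G_{-\ka}.
\end{equation}

Put $a(\ka)=\int\tr(qm_\ka)$. Since $\tr\Delta=\tr A-(\log\det F)'$, we have $\int\tr(r\widetilde m_\ka)=-a(\ka)$. Hence $a(-\ka)=-\overline{a(\ka)}$. Let a dot denote a variation of $q$, and let $\zeta=F^{-1}\dot F$. By \eqref{FG},
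\[
\dot\Delta=F^{-1}\dot QF-\zeta'+[\Delta,\zeta].
\]
Multiplying by $\si$ and integrating the trace, we get
\begin{equation}\label{grad}
2\dot a(\ka)=\int\tr(G_\ka\dot Q).
\end{equation}

\begin{lemma}\label{LD}
(i) If $\delta$ is small enough, then for $\ka\ge1$ and $q\in\cB_\ka$
\[
\beta_\ka(q):=\ve\int_\ka^\infty k^{2s}\Re a(k)\,dk\asymp\|Q\|_{s,\ka}^2 .
\]
(ii) As $\ka\to\pm\infty$, one has $\ka(G_\ka-\si)\to Q$ in $H^{-s-1}$, uniformly on precompact subsets of $H^s$.
\end{lemma}

\begin{proof}
(i) Substitute $m=(\pa+2k)^{-1}(r-mqm)$ into $a(k)$. The first term contributes $2k\|q\|_{-1,k}^2$ to $\ve\Re a(k)$. By \eqref{e4} and \eqref{Gam}, the second term is at most
\[
\|q\|_{-s-1,k}\|mqm\|_{s,k}\le Ck^{-4\nu}\|Q\|_{s,k}^4 .
\]
Its contribution to $\beta_\ka$ is at most $C\ka^{-2\nu}\|Q\|_{s,\ka}^4\le C\delta^2\|Q\|_{s,\ka}^2$. It remains to use \eqref{e3}.

(ii) By \eqref{RicD},
\[
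\ka(G_\ka-\si)-Q=-\Gamma'-\Gamma Q\Gamma+2\ka\si\Gamma^2(I+\Gamma)^{-1}.
\]
The first two terms tend to zero in $H^s$, since $\|\Gamma\|_{H^{s+1}}\le C\|Q\|_{s,\ka}\to0$. The last one tends to zero in $L^1$, since $|\ka|\|\Gamma\|_2^2\le C|\ka|^{-2\nu}\|Q\|_{s,\ka}^2$. Both spaces embed in $H^{-s-1}$.
\end{proof}

\subsection{Lax pairs and conservation laws.}
For $\ka\ge1$, let $\Phi^\ka$ be the flow of
\begin{equation}\label{Qk}
Q_t=i\ka^3[\si,G_\ka-G_{-\ka}] .
\end{equation}
By \eqref{FG}, it preserves the symmetry $\eta Q^*\eta=-Q$. By \eqref{grad}, it is Hamiltonian for the same Poisson structure as \eqref{NLS}, and its Hamiltonian is proportional to $\Re a(\ka)$.

For real $\vk\ne\pm\ka$, equations \eqref{NLS} and \eqref{Qk} are equivalent to the zero curvature condition
\begin{equation}\label{ZC}
A(\vk)_t=B'+[B,A(\vk)]
\end{equation}
with $B$ equal, respectively, to
\begin{align*}
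B_\infty(\vk)&=i\big(2\vk^2\si+2\vk Q+\si(Q'-Q^2)\big),\\
B_\ka(\vk)&=i\ka^3\Big(\frac{G_\ka}{\ka-\vk}+\frac{G_{-\ka}}{\ka+\vk}\Big).
\end{align*}
The first case is a direct computation, and the second follows from \eqref{FG}. In both cases $\eta B(\vk)^*\eta=-B(-\vk)$. By \eqref{grad}, \eqref{ZC} and \eqref{FG},
\[
2\,\frac{d}{dt}a(\vk)=\int\tr B\big([A(\vk),G_\vk]-G_\vk'\big)=0 .
\]
So both flows preserve $a(\vk)$ while the solution stays in $\cB_\vk$.

\subsection{Proof of Theorem \ref{T3}.}
{\bf Step 1.} Choose $\ka_0$ such that $\cK\subset c\,\cB_{\ka_0}$, where $c>0$ is a small constant. Let $\cK^*$ consist of all smooth $q\in\cB_{\ka_0}$ that have the same values $a(k)$, $k\ge\ka_0$, as some element of $\cK$. By Lemma \ref{LD}(i), the set $\cK^*$ lies in $\frac12\cB_{\ka_0}$ and is precompact in $H^s$. Equation \eqref{Qk} is an ordinary differential equation with a Lipschitz right-hand side, and it preserves smoothness. The flow $\Phi$ preserves its Hamiltonian. So (A) and (B) follow exactly as in Sect.~\ref{SProof1}.

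\smallskip\noindent{\bf Step 2.} By \eqref{e4} and \eqref{Gam}, we can fix $\vk\ge\ka_0$ so large that $\|Q\Gamma_\vk\|_{H^s}$ is as small as we wish on $\cK^*$. The problem $Z'=Q\Gamma_\vk Z$, $Z(0)=I$ is then solved by a Neumann series in $H^{s+1}(0,1)$. By \eqref{FG},
\[
Y=F\,e^{\vk\si x}Z\,F(0)^{-1}
\]
solves $Y'=A(\vk)Y$, $Y(0)=I$. Thus, on the closure of $\cK^*$, the matrices $Y^{\pm1}$ are bounded in $H^{s+1}(0,1)$ and depend continuously on $q$.

Along the curve $\Phi_t\Phi^\ka_{-t}q$, solve
\[
\Psi'=A(\vk)\Psi,\qquad\Psi_t=(B_\infty-B_\ka)(\vk)\Psi,\qquad\Psi(0,0)=I .
\]
The symmetries of $A$ and $B$ give
\[
(\Psi^*\eta\Psi)'=2\vk\,\Psi^*\eta\si\Psi,\qquad(\Psi^*\eta\Psi)_t=\Psi^*\eta E_\ka\Psi,
\]
where
\[
E_\ka=4i\vk Q-\frac{2i\vk\ka^3}{\ka^2-\vk^2}(G_\ka-G_{-\ka}).
\]
By Lemma \ref{LD}(ii), $E_\ka\to0$ in $H^{-s-1}$ uniformly on $\cK^*$. Note that $H^{s+1}$ is an algebra, and that the matrices $\eta$ and $\eta\si$ are $I$ and $\si$ in some order. Hence, for $f\in C_c^\infty(0,1)$,
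\[
\Big|\frac d{dt}\int f\Psi^*\Psi\Big|+\Big|\frac d{dt}\int f\Psi^*\si\Psi\Big|\le o(1)\,|\Psi(0,t)|^2 .
\]

Apply this to the sequences in (C), and denote their limits by $q$ and $\widetilde q$. As in Sect.~\ref{SProof1}, Gronwall's inequality bounds $\Psi_n(0,t)$. Along a subsequence, $\Psi_n(\cdot,0)\to\Psi$ and $\Psi_n(\cdot,t_n)\to\widetilde\Psi$ in $H^{s+1}(0,1)$. The limits solve the systems with the potentials $Q$ and $\widetilde Q$, the matrix $\Psi$ is invertible, and
\[
\widetilde\Psi^*\widetilde\Psi=\Psi^*\Psi,\qquad\widetilde\Psi^*\si\widetilde\Psi=\Psi^*\si\Psi .
\]
So $U=\widetilde\Psi\Psi^{-1}$ is unitary and commutes with $\si$. Therefore
\[
U'=\widetilde QU-UQ .
\]
The left-hand side is block diagonal, while the diagonal blocks of the right-hand side are zero. Hence $U=\diag(U_1,U_2)$ is constant and $\widetilde q=U_1qU_2^*$. This proves (C). \qed

\subsection{An identity for the phase.}
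From now on $N_1=N_2=1$. Let $q(t)\in\cK^*$ solve \eqref{NLS}, and let $\ka\ge\ka_0$. Put
\[
\rho_\ka=qm_\ka,\qquad I_\ka=\int\rho_\ka^2 .
\]
By \eqref{FG}, the columns of $F$ are the directions of the Floquet solutions, whose multipliers are $e^{\pm(\ka+a(\ka))}$. These are distinct, since $|a(\ka)|\le C\delta^2<1$. The Lax pair preserves Floquet solutions. So it has solutions
\[
\psi=\psi_1\binom1{m_\ka},\qquad\phi=\phi_2\binom{\widetilde m_\ka}1
\]
with nonvanishing $\psi_1$ and $\phi_2$. Let $\Theta_\ka(t)=\int\log\psi_1$. We have
\[
(\log\psi_1)'=\ka+\rho_\ka,\qquad(\log\psi_1)_t=i\big(2\ka^2-qr+(2\ka q+q')m_\ka\big).
\]
Integrate $q'm_\ka$ by parts and use \eqref{RicD}. This gives
\begin{equation}\label{Theta}
\frac{d\Theta_\ka}{dt}=i\big(2\ka^2-2\ve\|q\|_2^2+4\ka a(\ka)+I_\ka\big).
\end{equation}
The functional $I_\ka$ is not continuous in $H^s$. The next lemma shows that its time integral is.

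\begin{lemma}\label{LPhase}
Put $z=m_\ka\widetilde m_{2\ka}$ and
\[
S_\ka=\int\log\frac{1-m_{2\ka}\widetilde m_{2\ka}}{1-z},\qquad
R_\ka=-2\ka\int\frac{z\,(qm_\ka-r\widetilde m_{2\ka})}{1-z}.
\]
Then
\begin{equation}\label{tele}
I_\ka-I_{2\ka}=-i\frac{dS_\ka}{dt}+R_\ka .
\end{equation}
The functionals $S_\ka$ and $R_\ka$ are invariant under constant phases and continuous in $H^s$. On $\cK^*$,
\begin{equation}\label{ER}
|S_\ka|\le C\ka^{-1-2s},\qquad|R_\ka|\le C\ka^{-1-4s}.
\end{equation}
\end{lemma}

\begin{proof}
Write $k=2\ka$. Take $\psi$ at the parameter $\ka$ and $\phi$ at the parameter $k$, and consider their Wronskian $\Omega=\psi_1\phi_2(1-z)$. The matrices $A$ and $B_\infty$ are traceless, and
\[
A(\ka)-A(k)=(\ka-k)\si,\qquad B_\infty(\ka)-B_\infty(k)=2i(\ka-k)\big((\ka+k)\si+Q\big).
\]
Hence
\begin{align*}
(\log\Omega)'&=(\ka-k)\frac{1+z}{1-z},\\
(\log\Omega)_t&=2i(\ka+k)(\log\Omega)'+2i(\ka-k)\frac{qm_\ka-r\widetilde m_k}{1-z}.
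\end{align*}
The Floquet multipliers give $\int(\log\Omega)'=\ka-k+a(\ka)-a(k)$. Also $\int(qm_\ka-r\widetilde m_k)=a(\ka)+a(k)$. Therefore
\[
\frac d{dt}\int\log\Omega=i\big(2\ka^2+4\ka a(\ka)-2k^2-4ka(k)+R_\ka\big).
\]
On the other hand, the Wronskian of $\psi$ and $\phi$, both taken at the parameter $k$, is constant. Dividing $\Omega$ by it, we see that
\[
\int\log\Omega=\Theta_\ka-\Theta_k-S_\ka+\mathrm{const}.
\]
Now \eqref{tele} follows from \eqref{Theta}.

The invariance and the continuity are clear, and \eqref{Gam} gives $|S_\ka|\le C\ka^{-2\nu}$. The integral in $R_\ka$ is a sum of two pairings of $q$ or $r$ with a function $h$ equal to $zm_\ka/(1-z)$ or $z\widetilde m_k/(1-z)$. By \eqref{e4} and \eqref{Gam},
\[
\|h\|_{-s,\ka}\le\ka^{-2\nu}\|h\|_{s+1,\ka}\le C\ka^{-4\nu}.
\]
Thus $|R_\ka|\le C\ka^{1-4\nu}$, which is \eqref{ER}.
\end{proof}

\subsection{Proof of Theorem \ref{T4}.}
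The smooth solutions of \eqref{Wick} are $u(t)=e^{4i\ve t\|q\|_2^2}\,\Phi_tq$. Let smooth data $q_n$ converge in $H^s$. It suffices to show that the solutions $u_n$ converge in $C([-T,T];H^s)$, since a diagonal argument then gives a jointly continuous extension.

Take $\cK=\{q_n\}$. The set $\cK^*$ is invariant under constant phases, so it contains all $u_n(t)$. By Theorem \ref{T3}, the orbits $\cG u_n(t)$ converge uniformly in $t$. If $q_n\to0$, we are done. Otherwise the limiting orbit is nonzero for every $t$, because zero is a fixed point of the limiting flow.

Fix $\vk=\ka_0$. The Lax pair of \eqref{Wick} is obtained by adding $2i\ve\|u\|_2^2\si$ to $B_\infty$. Let $\psi=(\psi_1,\psi_2)^\top$, $\psi_2=m_\vk\psi_1$, be its Floquet solution for $u_n$, normalized by $\Theta_\vk(0)=0$. We omit the index $n$ where possible.

\smallskip\noindent{\bf Step 1. The functions $\psi_1$ converge.} The added term cancels the mass in \eqref{Theta}, so
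\[
\Theta_\vk(t)=it\big(2\vk^2+4\vk a(\vk)\big)+i\int_0^tI_\vk\,d\tau .
\]
For a fixed smooth solution, $I_\ka\to0$ as $\ka\to\infty$, uniformly on $[-T,T]$. Summing \eqref{tele}, we get
\[
\int_0^tI_\vk\,d\tau=\sum_{\ka=2^j\vk,\ j\ge0}\Big(-iS_\ka\Big|_0^t+\int_0^tR_\ka\,d\tau\Big).
\]
By Theorem \ref{T3}, each term converges as $n\to\infty$, uniformly in $t$. By \eqref{ER} and $s>-\frac14$, the series converges uniformly in $n$ and $t$. Thus $\Theta_\vk$ converges uniformly.

The function $\rho=\rho_\vk$ is invariant under constant phases, so it converges in $C_tH^s$. Since $(\log\psi_1)'=\vk+\rho$, the function $\log\psi_1$ converges in $C_tH^{s+1}(0,1)$.

\smallskip\noindent{\bf Step 2. The products $w=\psi_1\psi_2$ converge.} With $r=\ve\bar u$, the Lax pair gives
\[
w'=u\psi_2^2+r\psi_1^2,\qquad w_t=i\big(4\vk w+u\psi_2^2-r\psi_1^2\big)' .
\]
Since $u\psi_2^2=\rho w$, this is the linear equation
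\begin{equation}\label{weq}
w_t=i\big(4\vk w+2\rho w-w'\big)' .
\end{equation}
By Step 1, the functions $w=\psi_1^2m_\vk$ take values in a compact subset of $H^{s+1}(0,1)$. By \eqref{weq}, they are uniformly Lipschitz in $t$ as distributions. So they form a precompact set in $C_tH^{s+1}(0,1)$.

Let $w$ and $\widetilde w$ be two limit points. They have the same initial value, and they solve \eqref{weq} with the same limiting $\rho$. Multiplying $u$ by a constant phase multiplies $m_\vk$ by the conjugate phase. So, by Theorem \ref{T3} and Step 1,
\[
\widetilde w(\cdot,t)=c(t)\,w(\cdot,t),\qquad|c(t)|=1 .
\]
Moreover, $w(\cdot,t)\not\equiv0$, because $m_\vk\equiv0$ would force the potential to vanish. Near any given time, choose $f\in C_c^\infty(0,1)$ such that $y(t)=\int fw\ne0$, and put $\widetilde y=\int f\widetilde w=cy$. By \eqref{weq}, both functions are $C^1$ and $\widetilde y_t=c\,y_t$. Hence $(\widetilde y/y)_t=0$. So $c$ is locally constant, and $c\equiv1$. This proves the convergence of $w$.

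\smallskip\noindent{\bf Step 3.} By Steps 1 and 2, $m=m_\vk=w/\psi_1^2$ converges in $C_tH^{s+1}$. The Riccati equation reads $r-\ve m^2\bar r=h$, where $h=m'+2\vk m$. Since $|m|\le\frac12$, it can be solved for $r$:
\[
\ve\bar u=r=\frac{h+\ve m^2\bar h}{1-|m|^4}.
\]
By \eqref{e4}, $u_n$ converges in $C([-T,T];H^s)$. \qed

\end{document}
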